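\documentclass[10pt,twocolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Eh}{\widehat{\mathbb{E}}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\en}[1]{\|#1\|_{\wedge}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\title{Polynomial-time recovery of a Gaussian from samples truncated to an unknown semialgebraic set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the estimation of an $n$-dimensional Gaussian from samples that are observed only when they fall in an unknown set. Algorithms with running time polynomial in $n$ and $1/\epsilon$ were known for a halfspace and for an axis-aligned box. For other simple sets, such as an ellipsoid or an intersection of two halfspaces, the available bound was $n^{\poly(1/\epsilon)}$. We assume only that the set has probability at least $\alpha$ and that its boundary lies in the zero set of an unknown polynomial of degree $d$. This polynomial annihilates the jump of the observed density, which makes a structured matrix of moments rank deficient. The proposed algorithm finds one approximate null vector of this matrix and solves one least squares problem. We prove that it recovers the Gaussian to total variation distance $\epsilon$ with $(2nd/\alpha)^{O(d)}/\epsilon^2$ samples and operations. No smoothness, convexity or conditioning assumption is needed, and statistical query algorithms cannot reduce the exponent of $n$ to $o(d)$. We also recover the set when it is given by one polynomial inequality, and extend the method to log-concave polynomial exponential families and to linear regression.
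\end{abstract}

\section{Introduction}
Data are called truncated when the observations outside some survival set $S$ are never recorded. Fitting a normal law to such data is one of the oldest problems in statistics \cite{cohen}, and it has recently been taken up in high dimensions. Daskalakis et al.\ \cite{dgtz} showed that a Gaussian on $\R^n$ can be estimated to total variation distance $\epsilon$ in time $\poly(n/\epsilon)$, provided $S$ has constant probability and membership in $S$ can be tested. They also showed that estimation is impossible if $S$ is both unknown and arbitrary. Kontonis, Tzamos and Zampetakis \cite{ktz} proved that few samples suffice when $S$ comes from a class of small VC dimension. For diagonal covariances and sets of bounded Gaussian surface area, they gave an algorithm with running time $n^{\poly(1/\epsilon)}$. Lee, Mehrotra and Zampetakis \cite{lmz} extended this to all Gaussians and to certain exponential families; see also \cite{lmz2}. Statistical query algorithms cannot avoid such a running time for certain sets whose number of pieces grows with $1/\epsilon$ \cite{dkpz}.

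These results leave open whether time $\poly(n/\epsilon)$ is possible when the unknown set is simple. The question is posed in \cite{lmz} and answered there for a single halfspace and for an axis-aligned box, in each case by an argument specific to the shape. The halfspace case has since been sharpened \cite{lssw}. To our knowledge, the question has remained open even for an ellipsoid and for an intersection of two halfspaces. The general methods approximate the indicator of $S$ by a polynomial, and the degree needed to approximate a jump grows with the accuracy.

This paper answers the question for every semialgebraic set of bounded complexity. If $S$ is any Boolean combination of polynomial inequalities whose degrees sum to $d$, then the Gaussian can be recovered from its truncated moments of degree at most $6d+2$ by linear algebra. For fixed $d$ and fixed survival probability the cost is $n^{O(d)}/\epsilon^2$. We also show that the estimate degrades gracefully when $S$ is only close to such a set, at a rate that does not depend on $n$.

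The approach comes from imaging. Ongie, Biswas and Jacob \cite{obj}, building on \cite{oj}, study piecewise constant images $f$ whose edges lie in the zero set of a trigonometric polynomial $\mu$. Instead of approximating the edges, they use the exact relation $\mu\nabla f=0$, which makes a structured matrix of Fourier coefficients low-rank. A truncated Gaussian is a piecewise constant function multiplied by an unknown smooth factor, and it obeys a similar relation. However, the guarantees of \cite{obj} involve an incoherence measure that grows as the edge curve shrinks. Some such dependence is unavoidable if the edge polynomial is the goal, since a remote piece of the boundary hardly affects the data. Our main observation is that the edge polynomial need not be found. \emph{Every} approximate null vector of the moment matrix determines the smooth factor, with an error that is independent of the geometry of $S$.

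Several ingredients have appeared before. For exact moments, Lasserre and Putinar \cite{lp} used Stokes' formula to recover an algebraic boundary under a known exponential density. Br\'ehard, Joldes and Lasserre \cite{bjl} recovered the boundary and an unknown density together, by solving a linear system of the kind used here. These are identification results, and we know of no error or sample bounds for them. Weights that vanish on a \emph{known} boundary are standard in score matching \cite{hyv,lkw}. The use of polynomial anti-concentration \cite{cw} for truncated data is due to \cite{dgtz}. Our contribution is the estimator, a stability bound for it that holds uniformly over all sets of a given degree and mass, and the polynomial-time guarantees that follow.

\subsection{Notation}
We write $\PP_k$ for the real polynomials on $\R^n$ of degree at most $k$, and $\PP_k^m$ for $m$-tuples of them. The Euclidean norm is $|\cdot|$, and $t_+=\max(t,0)$. A density and its measure share a symbol. The norm $\|\cdot\|_b$ is that of $L^b(\gamma)$, where $\gamma$ is the untruncated density, and $\|\cdot\|=\|\cdot\|_2$. The letter $C$ denotes universal constants. With $d$, $r$, $\alpha$ as in Section~\ref{sec:background}, the letter $K$ denotes quantities of the form
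\[
K=\big(C(d+r)/\alpha\big)^{C(d+r)} .
\]
Both may change between occurrences, and $K$ never depends on $n$. We write $A\lesssim B$ for $A\le KB$, and $A\asymp B$ when $A\lesssim B\lesssim A$. Running times count real arithmetic operations and square roots.

\section{Background}\label{sec:background}
\subsection{Truncated densities with algebraic edge sets}
Let $\gamma=e^{U}$ be a log-concave probability density on $\R^n$, where $U\in\PP_r$ and $r\ge2$, and let $\Sigma$ be its covariance matrix. The case $r=2$ is that of an arbitrary nondegenerate Gaussian. A point $x$ drawn from $\gamma$ is recorded with probability $w(x)$, where the \emph{selection function} $w:\R^n\to[0,1]$ is measurable. The observations then have the density
\begin{equation}\label{eq:model}
\rho=\frac{w\gamma}{\int w\,d\gamma},\qquad\text{where}\quad \int w\,d\gamma\ge\alpha>0 .
\end{equation}
In particular $\rho\le\gamma/\alpha$. Truncation to $S$ is the case $w=1_S$. Both $\gamma$ and $w$ are unknown. We write $\E$ for expectation under $\rho$.

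\begin{defn}\label{def:degree}
Let $d\ge1$. The function $w$ has \emph{degree at most $d$} if there is a nonzero $p\in\PP_d$ such that $w$ is constant on each connected component of $\{p\ne0\}$. We call $p$ an \emph{edge polynomial}.
\end{defn}

The indicator of any set whose boundary lies in $\{p=0\}$ has this property. So does any function of the signs of polynomials $p_1,\dots,p_k$, with $p=p_1\cdots p_k$. Thus an ellipsoid has degree at most $2$, a polytope with $k$ facets has degree at most $k$, and a union of $k$ ellipsoids has degree at most $2k$. The zero set of $p$ may be singular or reducible, and it may be larger than the actual edge set.

\subsection{Annihilation of the moments}
For a polynomial vector field $\psi$, define
\[
\DD\psi=\gamma^{-1}\dv(\gamma\psi)=\dv\psi+\nabla U\cdot\psi .
\]
The mean of $\DD\psi$ is zero under $\gamma$, but under $\rho$ there is a boundary term. Multiplication by the edge polynomial removes it. This is the counterpart of the relation $\mu\nabla f=0$ in \cite{obj}.

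\begin{lem}\label{lem:ann}
If $p$ is an edge polynomial for $w$, then $\E[\DD(p\phi)]=0$ for every polynomial vector field $\phi$.
\end{lem}

See Appendix A for the proof. The relation is bilinear in the unknowns $p$ and $\nabla U$. As in \cite{bjl}, it becomes linear if their product is treated as a new unknown: the pair $(h,g)=(p,p\nabla U)$ solves
\begin{equation}\label{eq:ann}
\E[\dv(h\phi)+g\cdot\phi]=0\quad\text{for all }\phi\in\PP_L^n .
\end{equation}
Here $h\in\PP_d$ and $g\in\PP^n_{d+r-1}$, and throughout we set
\[
L=3d+r-1,\qquad M=2L,\qquad J=\dim\PP_M=\tbinom{n+M}{M}.
\]
In terms of the moments $m_\kappa=\E[x^\kappa]$, the equation for $\phi=x^\kappa e_i$ reads
\begin{equation}\label{eq:matrix}
\sum_\lambda(\kappa_i+\lambda_i)\,m_{\kappa+\lambda-e_i}\,h_\lambda+\sum_\lambda m_{\kappa+\lambda}\,g_{i,\lambda}=0 .
\end{equation}
Hence $(p,p\nabla U)$ lies in the nullspace of a matrix $\TT(m)$ made of $n$ stacked blocks with a weighted multi-level Hankel structure.

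\section{Recovery from truncated samples}\label{sec:recovery}
Suppose we have $N$ independent samples from $\rho$. Let $\Eh$ be the empirical mean, and put $\en{\phi}^2=\Eh|\phi|^2$. We measure the failure of \eqref{eq:ann} by the residual
\begin{equation}\label{eq:res}
R(h,g)=\max_{\phi\in\PP_L^n,\ \en{\phi}\le1}\Eh[\dv(h\phi)+g\cdot\phi].
\end{equation}
The proposed algorithm has three steps.
\begin{enumerate}
\item Apply an affine change of coordinates so that $\Eh[x]=0$ and $\Eh[xx^T]=I$.
\item Among the pairs $h\in\PP_d$, $g\in\PP^n_{d+r-1}$ with $\en{h}=1$, find a pair $(\hat h,\hat g)$ whose residual is at most twice the minimum.
\item Choose $\hat U\in\PP_r$ to minimize $\en{\hat g-\hat h\nabla\hat U}$, and return it in the original coordinates.
\end{enumerate}
When $r=2$, the estimate $\hat\gamma$ is the Gaussian proportional to $e^{\hat U}$. If a step is undefined or $e^{\hat U}$ is not integrable, we return an arbitrary Gaussian.

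Let $t_i$ be the vector of left-hand sides of \eqref{eq:matrix}, evaluated at the empirical moments, and let $G$ be the empirical moment matrix on $\PP_L$. Then $R(h,g)^2=\sum_i t_i^TG^{-1}t_i$. After $g$ is eliminated by least squares, Step 2 is a symmetric eigenvalue problem. If its matrix is singular, Gaussian elimination gives a null vector. Otherwise the factor two is reached by $O(\log J)$ steps of inverse iteration, started from each vector of an orthonormal basis. The whole algorithm takes $NJ^{O(1)}$ operations.

\subsection{Role of the divergence operator}
The analysis depends on $w$ only through $d$ and $\alpha$. It depends on $\gamma$ only through $r$ and the affine invariant quantity
\begin{equation}\label{eq:Lambda}
\Lambda_k=\max_{0\ne\psi\in\PP_k^n}\frac{\|\DD\psi\|}{\|\Sigma^{-1/2}\psi\|},
\end{equation}
which controls how errors in the moments enter the residual. It takes the place of the incoherence measure of \cite{obj}, but it does not involve the edge set.

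\begin{prop}\label{prop:Lambda}
If $\gamma$ is Gaussian, then $\Lambda_k\le\sqrt{k+1}$. In general, $\Lambda_k\le C^{k+r}n$.
\end{prop}
The proof is in Appendix A.

\subsection{Main results}
Our first theorem treats Gaussians, for which $M=6d+2$ and $J\le(n+1)^{6d+2}$.

\begin{thm}\label{thm:main}
Let $\gamma$ be any nondegenerate Gaussian on $\R^n$, and let $w$ have degree at most $d$ and satisfy \eqref{eq:model}. Let $0<\epsilon,\beta\le1/2$. There is a universal constant $C$ such that, if
\begin{equation}\label{eq:N}
N\ \ge\ \Big(\frac{Cd}{\alpha}\Big)^{Cd}\,\frac{J}{\beta\epsilon^2},
\end{equation}
then $\TV(\gamma,\hat\gamma)\le\epsilon$ with probability at least $1-\beta$.
\end{thm}

For fixed $d$ and $\beta$, the number of samples and the running time are polynomial in $n$, $1/\epsilon$ and $1/\alpha$. The dependence $1/\epsilon^2$ is the same as without truncation. No bound on the mean, on the condition number of $\Sigma$, or on the coefficients of $p$ is required.

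For potentials of higher degree we measure the error of the score $\nabla U$ in the metric of $\gamma$.

\begin{thm}\label{thm:exp}
Let $\gamma=e^U$ be log-concave with $U\in\PP_r$, and let $w,\epsilon,\beta$ be as in Theorem~\ref{thm:main}. If $N\ge Kn^2J/(\beta\epsilon^2)$, then
\[
\|\Sigma^{1/2}\nabla(\hat U-U)\|\le\epsilon
\]
with probability at least $1-\beta$.
\end{thm}

Both theorems follow from the deterministic bound of Section~\ref{sec:null}. The details are in Appendix B.

\subsection{Recovery under model-mismatch}
The true selection rule may be only close to one of low degree. The same algorithm then still applies.

\begin{thm}\label{thm:mismatch}
In the setting of Theorem~\ref{thm:main}, suppose the samples are instead selected by a measurable $w':\R^n\to[0,1]$ with $\int|w-w'|\,d\gamma\le\eta$, where $0<\eta\le\alpha/8$. If \eqref{eq:N} holds, then with probability at least $1-\beta$,
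\[
\TV(\gamma,\hat\gamma)\le\epsilon+K\eta\log^{6d+2}(1/\eta).
\]
\end{thm}

The second term does not depend on $n$, and its dependence on $\eta$ is optimal up to the logarithms. Indeed, if $\TV(\gamma,\gamma')=\eta$, then the density proportional to $\min(\gamma,\gamma')$ arises from either Gaussian through a selection function within $\eta$ of the constant $1$.

\subsection{Recovery of the truncation set}
When $S$ is given by one polynomial inequality, we can recover the set as well. Draw $y_1,\dots,y_{N'}$ from the estimate $\hat\gamma$, and let $\hat q$ approximately solve the convex program
\begin{equation}\label{eq:set}
\min_{q\in\PP_d}\ \frac1{N'}\sum_{j=1}^{N'}q(y_j)_+\quad\text{s.t.}\quad\Eh q=1,\ \ \Eh q^2\le B .
\end{equation}
The parameters $B$ and $N'$ are specified in Appendix B.

\begin{thm}\label{thm:set}
Let $\gamma$ be Gaussian and $w=1_S$, where $S=\{p>0\}$, $p\in\PP_d$ and $\gamma(S)\ge\alpha$. Let $\alpha$ be known and $0<\epsilon\le1/2$. With $(nd/(\alpha\epsilon))^{O(d)}$ samples and operations, we obtain $\hat\gamma$ and $\hat S=\{\hat q>0\}$ such that, with probability at least $9/10$,
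\[
\gamma(S\triangle\hat S)\le\epsilon\alpha/2\quad\text{and}\quad\TV\big(\rho,\hat\gamma(\,\cdot\mid\hat S)\big)\le\epsilon .
\]
\end{thm}

Thus polynomial threshold functions of fixed degree and non-negligible mass are properly learnable from positive examples under an unknown Gaussian. For a known Gaussian, related results appear in \cite{cds,dks18}. The second stage \eqref{eq:set} rests on the familiar fact that such a function is determined by its low-degree moments. The new step is obtaining $\hat\gamma$ first.

\section{Approximate nullspace and stability}\label{sec:null}
In this section the samples play no role. Let $\Eh$ be any linear functional on $\PP_M$ with $\Eh1=1$, and define the moment error
\begin{equation}\label{eq:delta}
\delta=\max\big\{|\Eh\psi-\E\psi|:\ \psi\in\PP_M,\ \|\psi\|\le1\big\}.
\end{equation}

\subsection{Approximate null vectors}
Our first lemma says that truncation cannot hide a polynomial of low degree. It holds for every log-concave density $\gamma$ and every $w$ satisfying \eqref{eq:model}.

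\begin{lem}\label{lem:norms}
Let $q\in\PP_M$ and $\phi\in\PP_M^m$, with $m$ arbitrary.
\begin{enumerate}
\item[(a)] $\|q\phi\|\asymp\|q\|\,\|\phi\|$ and $\E|\phi|^2\asymp\|\phi\|^2$.
\item[(b)] There is a $K$ such that, if $\delta\le1/K$, then $\Eh|\phi|^2\asymp\|\phi\|^2$ for all $\phi\in\PP_L^m$.
\end{enumerate}
\end{lem}

See Appendix A for the proof. The matrix $\TT(m)$ may have many null vectors, and many more approximate ones. The next theorem shows that it does not matter which one Step 2 finds.

\begin{thm}\label{thm:stab}
Let $w$ have degree at most $d$. There is a $K$ such that, if $\delta\le1/K$, then the algorithm is well defined and
\[
\|\Sigma^{1/2}\nabla(\hat U-U)\|\le K\Lambda_{d+L}\,\delta .
\]
\end{thm}

The proof, in Appendix B, tests \eqref{eq:ann} against $\phi=p^2(\hat g-\hat h\nabla U)$. This field vanishes on the true edge set, so it removes the boundary term even if $\hat h$ does not. What remains is the mean of a square. The algorithm never needs to know this field, because the residual is a maximum over all fields of degree $L$. This is the reason for the choice of $L$.

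\subsection{Annihilation along one direction}
The argument can be run one coordinate at a time, under weaker assumptions. We say $w$ has \emph{degree at most $d$ in direction $i$} if there is a nonzero $p\in\PP_d$ such that, on each line parallel to $e_i$, $w$ is constant on every interval where $p\ne0$. The constants may vary from line to line.

Take $r=2$. The \emph{scalar algorithm} omits Step 1, uses scalar $g$ and $\phi$, and replaces $\dv$ by $\partial_i$ in \eqref{eq:res}. It returns an affine function $\hat s$ minimizing $\en{\hat g-\hat h\hat s}$.

\begin{thm}\label{thm:dir}
Let $\gamma$ be any log-concave density under which $x_i$, given the other coordinates, has the law $\NN(f,\sigma^2)$, with $f$ an affine function of those coordinates. Put $s=-(x_i-f)/\sigma^2$. Let $w$ satisfy \eqref{eq:model} and have degree at most $d$ in direction $i$. There is a $K$ such that $\delta\le1/K$ implies $\sigma\|\hat s-s\|\le K\delta$.
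\end{thm}

\begin{cor}[Regression]\label{cor:reg}
Let $x\in\R^{n-1}$ have an unknown log-concave density, and let $y=f(x)+\sigma z$, with $f$ affine and $z$ an independent standard normal variable. Suppose the selection function $w(x,y)$ satisfies \eqref{eq:model} and has degree at most $d$ in the direction of $y$. Under \eqref{eq:N}, with probability at least $1-\beta$, we obtain estimates with
\[
|\sigma^2/\hat\sigma^2-1|\le\epsilon,\qquad\|\hat f-f\|\le2\epsilon\sigma .
\]
\end{cor}

Regression with unknown truncation of the response is treated in \cite{lmz} for Gaussian features, and in polynomial time for more general features in \cite{kmkc}. In Corollary~\ref{cor:reg} the truncation thresholds may depend on the features, and $w$ may include an arbitrary factor that depends on $x$ alone.

\begin{cor}[Many constraints]\label{cor:many}
Let $\gamma$ be Gaussian, with $\lambda_{\max}(\Sigma)/\lambda_{\min}(\Sigma)\le\kappa$. Let $w$ satisfy \eqref{eq:model} and have degree at most $d$ in each coordinate direction. If $N\ge Kn\kappa J/(\beta\epsilon^2)$, we obtain a Gaussian $\hat\gamma$ with $\TV(\gamma,\hat\gamma)\le\epsilon$ with probability at least $1-\beta$.
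\end{cor}

This covers Boolean combinations of any number of inequalities, provided that for each variable the degrees of the inequalities involving it sum to at most $d$. Axis-aligned boxes and the cone $\{x_1<\dots<x_n\}$ are examples with $d=2$.

\subsection{Necessity of the degree}
The number of moments must grow linearly with $d$. The following is a variant of the construction in \cite{dkpz}, included to display this dependence.

\begin{prop}\label{prop:lower}
There is a universal $c>0$ with the following property. For every $d\ge1$ and $\tau=c/\sqrt d$, there is a univariate polynomial $p$ of degree at most $d$ such that $\NN(\tau,1)$ gives $\{p>0\}$ probability at least $1/2$ and, conditioned on this set, has the same first $d$ moments as $\NN(0,1)$.
\end{prop}

We combine it with a result of \cite{dks17}. Fix a law $A$ on $\R$ that has the first $d$ moments of $\NN(0,1)$ and finite $\chi^2$-divergence from it. For a unit vector $v$, let $P_v$ have the law $A$ along $v$ and an independent standard Gaussian law on $v^\perp$. Then, as $n\to\infty$, a statistical query algorithm that distinguishes $\NN(0,I)$ from every $P_v$ must make $2^{n^{\Omega(1)}}$ queries or use tolerance $n^{-\Omega(d)}$.

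The law $A$ in Proposition~\ref{prop:lower} has density at most twice that of $\NN(\tau,1)$, so its $\chi^2$-divergence is finite. The corresponding $P_v$ is $\NN(\tau v,I)$ truncated to $\{p(v\cdot x)>0\}$. An estimator with $\epsilon$ a small multiple of $d^{-1/2}$ would distinguish it from $\NN(0,I)$. Hence the exponent of $n$ in Theorem~\ref{thm:main} is optimal in this model up to a constant factor, already for $\alpha=1/2$.

\section{Discussion}
It is instructive to compare the algorithm with weighted score matching \cite{hyv,lkw}. If the edge polynomial were known, one could fix $h=p$, substitute $g=p\nabla\hat U$ in \eqref{eq:ann}, and solve for $\hat U$. When it is unknown, the natural problem is bilinear. The lifting from $(p,\nabla U)$ to $(p,p\nabla U)$ is a linear relaxation of that problem, and Theorem~\ref{thm:stab} says that the relaxation loses no information about $U$.

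Table~\ref{table} compares our setting with that of \cite{obj}. The essential difference is the target. There the discontinuous function is wanted, so the conditioning depends on the shape of its edges. Here the discontinuous function is a nuisance, and its edges only have to be cancelled. Cancelling a jump takes degree $d$ at every accuracy, which explains the gain over the approximation methods of \cite{ktz,lmz}.

\begin{table}[t]
\centering
\begin{tabular}{c|c|c}
 & Imaging \cite{obj} & Proposed\\ \hline
Data & Fourier samples & empirical moments\\
Annihilation & $\mu\nabla f=0$ & $p\nabla\rho=\rho\,p\nabla U$\\
Lifted matrix & $2$ Toeplitz blocks & $n$ Hankel blocks\\
Target & the image $f$ & the smooth factor $\gamma$\\
Conditioning & edge geometry & degree and mass\\ \hline
\end{tabular}
\vspace{0.5em}
\caption{Two uses of an annihilating polynomial}
\label{table}
\end{table}

We have not optimized the exponent $6d+2$ or the factor $K$. In particular, we claim no improvement for a single halfspace or a box, where specialized methods are available \cite{lmz,lssw}.

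\section{Conclusion}
We showed that a Gaussian truncated to an unknown semialgebraic set of bounded complexity can be estimated in polynomial time, at the rate $N^{-1/2}$. The method carries the annihilation relation for piecewise constant images over to a matrix of moments. Its analysis shows that any approximate null vector of this matrix reveals the score of the untruncated density.

Two questions remain. We recover the set only when it is given by one inequality, and we do not know whether general Boolean combinations can be recovered in polynomial time. It would also be of interest to decide whether the factor $\alpha^{-O(d)}$ can be replaced by a fixed power of $1/\alpha$.

\section{Appendix A: Polynomial Bounds}
\subsection{Preliminaries}
We use two inequalities of Carbery and Wright \cite[Theorems 7 and 8]{cw}. For every log-concave probability measure $\gamma$ on $\R^n$ and every nonzero $q\in\PP_k$ with $k\ge1$,
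\begin{align}
\|q\|_b&\le(Cb)^k\|q\|_1 &&(b\ge1),\label{eq:cw1}\\
\gamma\{|q|\le t\|q\|_1\}&\le Ck\,t^{1/k} &&(t>0).\label{eq:cw2}
\end{align}
Applying them to $q=|\phi|^2$, for a nonzero $\phi\in\PP_k^m$, gives
\begin{align}
\|\phi\|_b&\le(Cb)^k\|\phi\| &&(b\ge2),\label{eq:cw3}\\
\gamma\{|\phi|\le t\|\phi\|\}&\le Ck\,t^{1/k} &&(t>0).\label{eq:cw4}
\end{align}

\subsection{Proof of Lemma \ref{lem:ann}}
Fix $i$ and a scalar polynomial $\phi$, and put $F=p\phi\gamma$. Consider a line parallel to $e_i$. If $p$ vanishes identically on it, so does $F$. Otherwise the zeros of $p$ cut the line into finitely many intervals, and $w$ is constant on each. The function $F$ vanishes at the finite endpoints. It tends to zero at infinity, because log-concave densities decay exponentially. Hence $w\,\partial_iF$ integrates to zero on the line. By Fubini's theorem,
\begin{equation}\label{eq:anni}
\E[\partial_i(p\phi)+p\phi\,\partial_iU]=0 .
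\end{equation}
Applying this to each component of a vector field and summing proves the lemma. \hfill$\square$

\subsection{Proof of Lemma \ref{lem:norms}}
We may assume that $q$ and $\phi$ are nonzero. By \eqref{eq:cw3},
\[
\|q\phi\|\le\|q\|_4\|\phi\|_4\lesssim\|q\|\,\|\phi\| .
\]
Take $t=(\alpha/(4CM))^M$, with $C$ as in \eqref{eq:cw4}. Each of the events $|q|\le t\|q\|$ and $|\phi|\le t\|\phi\|$ has $\gamma$-measure at most $\alpha/4$, and hence $\rho$-measure at most $1/4$. Therefore
\[
\tfrac12t^4\|q\|^2\|\phi\|^2\le\E|q\phi|^2\le\alpha^{-1}\|q\phi\|^2 .
\]
These bounds give the first claim of (a), and $q=1$ gives the second. For (b), note that $|\phi|^2\in\PP_M$, so
\[
\big|\Eh|\phi|^2-\E|\phi|^2\big|\le\delta\|\phi\|_4^2\lesssim\delta\,\E|\phi|^2 .
\]
For $\delta\le1/K$ the left side is at most $\frac12\E|\phi|^2$, and (a) completes the proof. \hfill$\square$

\subsection{Proof of Proposition \ref{prop:Lambda}}
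Under the change of variables $x'=Ax+b$, $\psi'=A\psi$, both $\DD\psi$ and $|\Sigma^{-1/2}\psi|$ are unchanged. So we may assume that $\gamma$ has mean zero and covariance $I$.

\subsubsection{Gaussian case}
Here $\DD\psi=\sum_i(\partial_i-x_i)\psi_i$. Integrating by parts gives
\[
\|\DD\psi\|^2=\|\psi\|^2+\sum_{i,j}\int\partial_i\psi_j\,\partial_j\psi_i\,d\gamma .
\]
The sum is at most $\sum_j\|\nabla\psi_j\|^2$. The Hermite expansion shows that $\|\nabla\psi_j\|^2\le k\|\psi_j\|^2$, so $\Lambda_k^2\le k+1$.

\subsubsection{General case}
By \cite[Theorem 5.14]{lv}, an isotropic log-concave density satisfies $\gamma(y)\ge2^{-n}\gamma(0)$ for $|y|\le1/9$, and $\sup\gamma\le2^{2n+4}\gamma(0)$. For such $y$ and every $x$, concavity of $U$ gives
\[
\nabla U(x)\cdot(y-x)\ge U(y)-U(x)\ge-5n .
\]
Minimizing over $y$ yields $|\nabla U(x)|\le45n-9\,x\cdot\nabla U(x)$. Since $\int x\cdot\nabla U\,d\gamma=-n$, we get $\|\nabla U\|_1\le54n$. H\"older's inequality gives $\|\nabla U\|^3\le\|\nabla U\|_1\|\nabla U\|_4^2$, so \eqref{eq:cw3} implies $\|\nabla U\|\le C^rn$.

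Fix $i$. By \eqref{eq:cw3}, $\|q\,\partial_iU\|\le a_i\|q\|$ for all $q\in\PP_k$, where $a_i=C^{k+r}\|\partial_iU\|$. Let $b_j$ be the norm of $\partial_i$ on $\PP_j$, so that $b_0=0$. For $q\in\PP_j$ with $1\le j\le k$,
\begin{align*}
\|\partial_iq\|^2&=-\int q\,(\partial_i^2q+\partial_iq\,\partial_iU)\,d\gamma\\
&\le(b_{j-1}+a_i)\,\|q\|\,\|\partial_iq\| .
\end{align*}
Thus $b_j\le b_{j-1}+a_i$, and so $b_k\le ka_i$. By the Cauchy--Schwarz inequality,
\[
\|\DD\psi\|\le(k+1)\sum_ia_i\|\psi_i\|\le(k+1)C^{k+r}\|\nabla U\|\,\|\psi\| .
\]
Enlarging $C$ gives the claim. \hfill$\square$

\section{Appendix B: Proofs of the Main Theorems}
\subsection{Proof of Theorem \ref{thm:stab}}
By Lemma~\ref{lem:norms}(b), $\en{\cdot}$ is a Hilbert norm on $\PP_L^m$, equivalent to $\|\cdot\|$ within a factor $K$. In particular all three steps are well defined. The hypotheses and the conclusion are affine invariant, so we work in the coordinates of Step 1. For $u\in\R^n$,
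\[
u^T\Sigma u=\min_{c\in\R}\|u\cdot x-c\|^2\asymp\min_{c\in\R}\en{u\cdot x-c}^2=|u|^2 .
\]
So factors of $\Sigma^{\pm1/2}$ can be absorbed into $K$.

Write $\Lambda=\Lambda_{d+L}$. For $h\in\PP_d$ and $\phi\in\PP_L^n$, the polynomial $\DD(h\phi)$ has degree at most $d+L+r-1\le M$. By \eqref{eq:delta}, \eqref{eq:Lambda} and Lemma~\ref{lem:norms}(a),
\begin{equation}\label{eq:err}
\big|(\Eh-\E)\DD(h\phi)\big|\lesssim\Lambda\delta\,\|h\|\,\|\phi\| .
\end{equation}
Scale the edge polynomial so that $\en{p}=1$. Then $\|p\|\asymp1$ and $\|\hat h\|\asymp1$.

\subsubsection{The residual is small}
For the pair $(p,p\nabla U)$, the quantity maximized in \eqref{eq:res} is $\Eh[\DD(p\phi)]$. By Lemma~\ref{lem:ann} and \eqref{eq:err},
\begin{equation}\label{eq:small}
R(\hat h,\hat g)\le2R(p,p\nabla U)\lesssim\Lambda\delta .
\end{equation}

\subsubsection{A small residual forces a factorization}
Put
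\[
v=\hat g-\hat h\nabla U\in\PP^n_{d+r-1},\qquad\phi=p^2v\in\PP_L^n .
\]
Then $\|\phi\|\lesssim\|v\|$, and
\[
\dv(\hat h\phi)+\hat g\cdot\phi=\DD(\hat h\phi)+|pv|^2 .
\]
The field $\hat h\phi$ is $p$ times a polynomial field, so $\E[\DD(\hat h\phi)]=0$ by Lemma~\ref{lem:ann}. Applying $\Eh$ and using \eqref{eq:err} and \eqref{eq:small}, we obtain
\begin{align*}
\en{pv}^2&\le R(\hat h,\hat g)\,\en{\phi}+\big|(\Eh-\E)\DD(\hat h\phi)\big|\\
&\lesssim\Lambda\delta\,\|v\| .
\end{align*}
By Lemma~\ref{lem:norms}, $\|v\|^2\lesssim\en{pv}^2$. Hence $\|v\|\lesssim\Lambda\delta$.

\subsubsection{Division by $\hat h$}
Step 3 projects $\hat g$ orthogonally onto the subspace $\{\hat h\nabla V:V\in\PP_r\}$, which contains $\hat h\nabla U$. So $\hat h\nabla(\hat U-U)$ is the projection of $v$. By Lemma~\ref{lem:norms} again,
\[
\|\nabla(\hat U-U)\|\lesssim\en{\hat h\nabla(\hat U-U)}\le\en{v}\lesssim\Lambda\delta .
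\]
This proves the theorem. \hfill$\square$

\subsection{Proofs of Theorems \ref{thm:main}, \ref{thm:exp} and \ref{thm:mismatch}}
\subsubsection{Sampling error}
Let $\psi_1,\dots,\psi_J$ be a basis of $\PP_M$ that is orthonormal in $L^2(\gamma)$. Then $\delta^2=\sum_j(\Eh\psi_j-\E\psi_j)^2$. For the empirical mean, each term has expectation at most $\E\psi_j^2/N\le1/(\alpha N)$. By Markov's inequality,
\begin{equation}\label{eq:sampling}
\delta^2\le\frac{J}{\alpha\beta N}
\end{equation}
with probability at least $1-\beta$. Together with Theorem~\ref{thm:stab} and Proposition~\ref{prop:Lambda}, this proves Theorem~\ref{thm:exp}.

\subsubsection{From the score to total variation}
Let $\gamma$ be Gaussian, and suppose $\theta=\|\Sigma^{1/2}\nabla(\hat U-U)\|\le1/2$. In coordinates where $\gamma=\NN(0,I)$, write $\nabla\hat U=b-Ax$ with $A$ symmetric. Then $\theta^2=|b|^2+\|A-I\|_F^2$. So $A\succeq I/2$ and $\hat\gamma=\NN(A^{-1}b,A^{-1})$. Since $t-\log(1+t)\le t^2$ for $|t|\le1/2$,
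\begin{align*}
\mathrm{KL}(\gamma\,\|\,\hat\gamma)&=\tfrac12\big(\operatorname{tr}A-n-\log\det A+b^TA^{-1}b\big)\\
&\le\tfrac12\|A-I\|_F^2+|b|^2\le\theta^2 .
\end{align*}
By Pinsker's inequality, $\TV(\gamma,\hat\gamma)\le\theta$. Theorem~\ref{thm:stab} and Proposition~\ref{prop:Lambda} now give
\begin{equation}\label{eq:tv}
\TV(\gamma,\hat\gamma)\le K\delta .
\end{equation}
For large enough $K$ this holds for all $\delta$, since it is trivial when $\delta>1/K$. Theorem~\ref{thm:main} follows from \eqref{eq:sampling} and \eqref{eq:tv}.

\subsubsection{Model-mismatch}
Let $\E'$ be expectation under the density proportional to $w'\gamma$. The masses of $w\gamma$ and $w'\gamma$ differ by at most $\eta$, so the latter is at least $\alpha/2$. For $\psi\in\PP_M$,
\[
|\E'\psi-\E\psi|\le\frac2\alpha\int|w-w'|\,|\psi|\,d\gamma+\frac{2\eta}{\alpha}\,\E|\psi| .
\]
We have $\E|\psi|\le\alpha^{-1/2}\|\psi\|$. Put $b=\log(1/\eta)\ge2$. Since $|w-w'|\le1$, H\"older's inequality and \eqref{eq:cw3} bound the integral by
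\[
\eta^{1-1/b}\|\psi\|_b\le e\,\eta\,(Cb)^M\|\psi\| .
\]
The bound \eqref{eq:sampling}, with $\alpha/2$ in place of $\alpha$, applies to $\Eh-\E'$. Hence, with probability at least $1-\beta$,
\[
\delta\le\sqrt{2J/(\alpha\beta N)}+K\eta\log^M(1/\eta).
\]
Theorem~\ref{thm:mismatch} follows from \eqref{eq:tv}. \hfill$\square$

\subsection{Proof of Theorem \ref{thm:set}}
Let $t=(\epsilon\alpha/(4Cd))^d$, with $C$ as in \eqref{eq:cw2}. Put $\xi=t\epsilon\alpha/K_1$, where $K_1$ is a sufficiently large quantity of type $K$, and $N'=\lceil J/\xi^2\rceil$. By \eqref{eq:sampling} and \eqref{eq:tv}, we can choose $N=(nd/(\alpha\epsilon))^{O(d)}$ so that, with probability at least $0.98$,
\[
\delta\le\xi\quad\text{and}\quad\TV(\gamma,\hat\gamma)\le\frac1{100N'}\le\frac{\epsilon\alpha}4 .
\]
On this event the $y_j$ can be coupled to independent samples from $\gamma$, and all of them agree with probability at least $0.99$.

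Let $\Phi(q)=\int q_+\,d\gamma$, and let $\tilde\Phi$ be the objective in \eqref{eq:set}. For samples from $\gamma$, symmetrization and the contraction principle \cite{lt} bound the expected supremum of $|\tilde\Phi-\Phi|$ over the unit ball of $\PP_d$ by $4\sqrt{J/N'}\le4\xi$. By Markov's inequality and homogeneity, with probability at least $0.96$,
\begin{equation}\label{eq:unif}
|\tilde\Phi(q)-\Phi(q)|\le100\,\xi\|q\|\quad\text{for all }q\in\PP_d .
\end{equation}
We assume from now on that all these events occur.

Since $p>0$ on $S$, the bounds \eqref{eq:cw1} and \eqref{eq:cw2} give $\|p\|\lesssim\E|p|=\E p$. For large $K_1$ it follows that $\|p\|\lesssim\Eh p$. Scale $p$ so that $\Eh p=1$. Then $\Eh p^2\le B$ for some $B$ of type $K$ that does not depend on $K_1$. With this $B$, the polynomial $p$ is feasible.

Every feasible $q$ has $1\le\Eh q^2\le B$, so $\|q\|_1\asymp\|q\|\asymp1$. The function $\tilde\Phi$ is sublinear, and by \eqref{eq:unif} it is $K$-Lipschitz in the norm $\en{\cdot}$. Projected subgradient descent therefore finds a feasible $\hat q$ within $\xi$ of the optimum in $K/\xi^2$ iterations.

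For any $q$, define
\[
\Psi(q)=\Phi(q)-\gamma(S)\,\E q=\int_{S\triangle\{q>0\}}|q|\,d\gamma .
\]
We have $\Psi(p)=0$ and $\Eh(\hat q-p)=0$. By \eqref{eq:unif} and \eqref{eq:delta},
\[
\Psi(\hat q)\le\Phi(\hat q)-\Phi(p)+\delta\|\hat q-p\|\lesssim\xi .
\]
Splitting $S\triangle\hat S$ according to whether $|\hat q|\le t\|\hat q\|_1$, and using \eqref{eq:cw2}, we obtain
\[
\gamma(S\triangle\hat S)\le\frac{\epsilon\alpha}4+\frac{\Psi(\hat q)}{t\|\hat q\|_1}\le\frac{\epsilon\alpha}2
\]
for large $K_1$. Finally, the functions $1_S\gamma$ and $1_{\hat S}\hat\gamma$ differ by at most $\gamma(S\triangle\hat S)+2\TV(\gamma,\hat\gamma)\le\epsilon\alpha$ in $L^1(dx)$, and the first has mass at least $\alpha$. Their normalizations are therefore within $\epsilon$ in total variation. \hfill$\square$

\subsection{Proofs of Theorem \ref{thm:dir} and its corollaries}
Put $\DD_i\psi=\partial_i\psi+s\psi$. The proof of \eqref{eq:anni} uses only the behavior of $w$ and $\gamma$ along lines parallel to $e_i$, where $\partial_i\gamma=s\gamma$. Hence $\E[\DD_i(p\phi)]=0$ for all polynomials $\phi$. Apply the one-dimensional Gaussian case of Proposition~\ref{prop:Lambda} conditionally on the other coordinates. This gives $\|\DD_i\psi\|\le\sqrt{k+1}\,\|\psi\|/\sigma$ for $\psi\in\PP_k$. Since Lemma~\ref{lem:norms} holds for every log-concave density, \eqref{eq:err} holds for $\DD_i$ with $1/\sigma$ in place of $\Lambda$.

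We now repeat the three parts of the proof of Theorem~\ref{thm:stab}. First, $R(\hat h,\hat g)\le2R(p,ps)\lesssim\delta/\sigma$. Second, with $v=\hat g-\hat hs$, the test function $\phi=p^2v$ gives $\|v\|^2\lesssim\en{pv}^2\lesssim\delta\|v\|/\sigma$. Third, $\hat h(\hat s-s)$ is the projection of $v$ onto $\hat h\PP_1$, so $\|\hat s-s\|\lesssim\|v\|\lesssim\delta/\sigma$. This proves Theorem~\ref{thm:dir}.

In Corollary~\ref{cor:reg}, the joint density of $(x,y)$ is log-concave. So \eqref{eq:sampling} and Theorem~\ref{thm:dir} give $\sigma\|\hat s-s\|\le\epsilon$. Write $\sigma\hat s=-\lambda z+u(x)$ with $u$ affine. Since $\sigma s=-z$ and $z$ is independent of $x$,
\[
(\lambda-1)^2+\|u\|^2\le\epsilon^2 .
\]
Thus $\lambda\ge1/2$, and $\hat s=-(y-\hat f)/\hat\sigma^2$ with $\hat\sigma^2=\sigma^2/\lambda$ and $\hat f=f+\sigma u/\lambda$. Both claimed bounds follow.

For Corollary~\ref{cor:many}, run the scalar algorithm in every direction, and collect the outputs in a field $\hat s$. Every conditional variance is at least $\lambda_{\min}(\Sigma)$, so
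\[
\|\hat s-\nabla U\|\lesssim\delta\sqrt{n/\lambda_{\min}(\Sigma)} .
\]
Let $\nabla\hat U$ be the projection of $\hat s$ onto $\{\nabla V:V\in\PP_2\}$ in the norm $\en{\cdot}$. By Lemma~\ref{lem:norms}(b), it obeys the same bound. Hence $\|\Sigma^{1/2}\nabla(\hat U-U)\|\lesssim\delta\sqrt{n\kappa}$, and we conclude as for Theorem~\ref{thm:main}. \hfill$\square$

\subsection{Proof of Proposition \ref{prop:lower}}
Let $\gamma_\tau=\NN(\tau,1)$. For univariate $q$ of degree at most $d$, Freud's inequality \cite{freud} states that
\[
\int|q'|\,d\gamma_\tau\le C\sqrt d\int|q|\,d\gamma_\tau .
\]
Take $\tau=(\log2)/(C\sqrt d)$. Expanding $q(x-\tau)$ in a Taylor series gives
\begin{align*}
\int q\,d\gamma_0&\le\int q\,d\gamma_\tau+\big(e^{C\tau\sqrt d}-1\big)\int|q|\,d\gamma_\tau\\
&=2\int q_+\,d\gamma_\tau .
\end{align*}
So the infimum $a$ of $\int q_+\,d\gamma_\tau$, subject to $\int q\,d\gamma_0=1$, is at least $1/2$.

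The infimum is attained. Otherwise a minimizing sequence would be unbounded, and after normalization a subsequence would converge to a nonzero $q\le0$ with $\int q\,d\gamma_0=0$, which is impossible. Let $p$ be a minimizer. Its zero set is finite, so the objective is differentiable at $p$. Hence there is a multiplier $\lambda$ with
\[
\int_{\{p>0\}}q\,d\gamma_\tau=\lambda\int q\,d\gamma_0
\]
for all $q$ of degree at most $d$. Taking $q=p$ gives $\lambda=a$, and taking $q=1$ gives $\gamma_\tau\{p>0\}=a\ge1/2$. Dividing by $a$ shows that the moments match. \hfill$\square$

\end{document}
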